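\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\LL}{\mathbb L\langle 1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Id}{Id}
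\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Classifying $2$-knots with cyclic commutator subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the group of a $2$-knot has nontrivial cyclic commutator subgroup, then it is $\Z/n\rtimes\Z$ for some odd $n$. For every such group we classify the locally flat $2$-knots up to ambient isotopy. When $n$ is a prime whose cyclotomic field has odd class number, the Casson-Gordon signatures of a single Seifert hypersurface determine the knot, and their possible values are described by explicit congruences. For example, the $2$-knots that share a group with the $2$-twist spun trefoil correspond bijectively to the integers congruent to $\pm1$ modulo $12$.
\end{abstract}

\maketitle

\section{Introduction}

\begin{question}
Given a group $\pi$, what are the isotopy classes of locally flat $2$-spheres in $S^4$ whose complement has fundamental group $\pi$?
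\end{question}

For $\pi=\Z$, Freedman and Quinn~\cite[Section~11.7]{FQ} proved that there is only the unknot. Hillman~\cite{Hil09} answered the question for the Baumslag-Solitar group $BS(1,2)$, and knots with other torsion-free solvable groups were analysed by Hillman and Hillman-Howie~\cite{Hil02,Hil11,HH13}. In all of these cases the knot exterior is determined by homotopy theoretic data.

The simplest $2$-knot groups with torsion are those with nontrivial finite commutator subgroup, and these behave differently. Hillman~\cite[Chapters~11, 15, and~17]{Hil02} listed the groups, studied the associated homotopy types, and observed that the surgery obstruction groups are large enough to produce infinitely many knots with a single such group. To our knowledge, the knots have not been classified for any of these groups, not even for the group $\Z/3\rtimes\Z$ of Example~12 in Fox's \emph{Quick trip}~\cite{Fox62}.

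In this article we answer the question whenever the commutator subgroup is cyclic. Apart from $\Z$, the $2$-knot groups with this property are
\[
\pi_n:=\langle a,t\mid a^n=1,\ tat^{-1}=a^{-1}\rangle, \qquad n=2m+1\geq 3,
\]
where $t$ is a meridian; see~\cite[Chapter~15]{Hil02} or Lemma~\ref{lem:cover}. They are the groups of the $2$-twist spins of two-bridge knots. We do not treat noncyclic finite commutator subgroups.

A \emph{marking} of a knot with group $\pi_n$ is a choice of generator $a$ of the commutator subgroup, up to inversion. We classify marked knots, up to isotopies that respect the markings. The classification of unmarked knots is obtained by passing to the orbits of the finite group $(\Z/n)^\times/\{\pm1\}$, which permutes the markings of each knot.

Write $M(K)$ for the closed $4$-manifold obtained by surgery on a marked knot $K$, and put $\zeta=e^{2\pi i/n}$. Let $U_n$ be the group of units $u\in\Z[\Z/n]$ of augmentation $1$ with $\ol u=u$, and let
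\[
\Wh^-(\pi_n):=\{x\in\Wh(\pi_n)\mid \ol x=-x\}.
\]
We use four invariants.
\begin{itemize}
\item The first $k$-invariant of $M(K)$ gives an element $k(K)\in(\Z/n)^\times$ (Definition~\ref{def:k}).
\item There is a preferred homotopy equivalence from $M(K)$ to a mapping torus of a lens space. Its Whitehead torsion is $\tau(K)\in\Wh^-(\pi_n)$ (Definition~\ref{def:tau}).
\item For $1\leq j\leq m$, the Casson-Gordon signature of a capped off Seifert hypersurface, at the character $a\mapsto\zeta^j$, is $\rho_j(K)\in\Q$ (Definition~\ref{def:rho}). Invariants of this kind for $2$-knots are due to Ruberman~\cite{Rub83}.
\item If $K$ and $K'$ have the same $k$ and $\tau$, then they have a relative discriminant $\delta(K,K')\in U_n/U_n^2$ (Definition~\ref{def:delta}).
\end{itemize}
The last two will take their values in the group
\[
A_n:=\big\{(\alpha_1,\dots,\alpha_m,u)\in(2\Z)^m\times U_n/U_n^2 \;\big|\; (-1)^{\alpha_j/2}\,u(\zeta^j)>0\text{ for every }j\big\}.
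\]

\begin{theorem}\label{thm:main}
Let $n\geq3$ be odd. Marked $2$-knots $K$ and $K'$ with group $\pi_n$ are isotopic if and only if:
\begin{enumerate}[(i)]
\item\label{item:k} $k(K)=k(K')$;
\item\label{item:tau} $\tau(K)=\tau(K')$;
\item\label{item:rho} $\rho_j(K)=\rho_j(K')$ for $j=1,\dots,m$; and
\item\label{item:delta} $\delta(K,K')=1$.
\end{enumerate}
Every element of $(\Z/n)^\times\times\Wh^-(\pi_n)$ occurs as $(k(K),\tau(K))$. Moreover, for fixed $K$, the assignment
\[
K'\mapsto\big(\rho_1(K')-\rho_1(K),\dots,\rho_m(K')-\rho_m(K),\ \delta(K,K')\big)
\]
is a bijection from the isotopy classes of marked knots satisfying \eqref{item:k} and \eqref{item:tau} to $A_n$.
\end{theorem}

The theorem shows that if the first three conditions hold, then $\delta(K,K')$ is represented by a totally positive unit. So \eqref{item:delta} can be omitted exactly when every totally positive element of $U_n$ is a square. As for \eqref{item:tau}, the group $\Wh^-(\pi_n)$ is built from a Nil group and a subgroup of the $2$-torsion of $\wt K_0(\Z[\Z/n])$; see Proposition~\ref{prop:wh}.

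In Section~\ref{sec:primeintro} we describe a range of cases in which only the signatures are needed, together with some consequences. Section~\ref{sec:outline} summarises the proof.

\subsection{Commutator subgroups of prime order}\label{sec:primeintro}

Let $h_p$ denote the class number of the $p$th cyclotomic field. It is odd, for instance, for every odd prime $p<100$ other than $29$~\cite{Was97}. For a marked knot with group $\pi_p$ we put $\sigma_j(K):=p\,\rho_j(K)$.

\begin{theorem}\label{thm:prime}
Let $p=2m+1$ be a prime with $h_p$ odd. Then $K\mapsto(\sigma_1(K),\dots,\sigma_m(K))$ is a bijection from the isotopy classes of marked $2$-knots with group $\pi_p$ to the set of $m$-tuples of odd integers such that:
\begin{enumerate}[(a)]
\item\label{item:modp} $\sigma_j\equiv j^2\sigma_1\not\equiv0\pmod p$ for every $j$; and
\item\label{item:mod4} $\sigma_1+\dots+\sigma_m\equiv pm+1-\big(\frac{2\sigma_1}{p}\big)\pmod 4$, where the last term is the Legendre symbol.
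\end{enumerate}
\end{theorem}

For $p=3$ this says that the knots with the group of Fox's example are indexed by the integers congruent to $\pm1$ modulo $12$. In Section~\ref{sec:corollaries} we also deduce, for each $p$ as in the theorem, a criterion for a knot with group $\pi_p$ to be a twist spin: it suffices that it bound a punctured lens space $L(p,q)$. Furthermore, every knot with group $\pi_p$ is isotopic to its Gluck twist and to its mirror image, and is the fixed set of a locally linear $\Z/d$-action on $S^4$ for every odd $d>1$.

\subsection{Proof outline}\label{sec:outline}

We work with the closed manifolds $M(K)$, and return to knots by surgery on a circle followed by Freedman's recognition of $S^4$.
\begin{enumerate}
\item Marked knots correspond to closed spin $4$-manifolds with fundamental group $\pi_n$ and vanishing Euler characteristic. Between two of these with the same $k$-invariant there is exactly one homotopy class of homotopy equivalences that respects all the data (Section~\ref{sec:setup}). Thanks to the spin structures, knots therefore correspond to the elements of a structure set, with no further quotient.
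\item We identify $L_5^s(\pi_n)/L_4(1)$ with $A_n$, and show that the signature coordinates measure the change in the $\rho_j$ (Sections~\ref{sec:rho} and~\ref{sec:obstruction}).
\item We show that $L_4^s(\pi_n)$ is torsion-free, and deduce that every torsion permitted by duality is realised (Section~\ref{sec:torsion}).
\item The surgery exact sequence then gives Theorem~\ref{thm:main} (Section~\ref{sec:proof}). Theorem~\ref{thm:prime} follows from computations with units and with the signatures of lens spaces (Section~\ref{sec:prime}).
\end{enumerate}

The passage from $K$ to $M(K)$ is used throughout~\cite{Hil02}. Classification by a torsion and a $\rho$-invariant goes back to Wall's work on fake lens spaces~\cite[Chapter~14E]{Wall}. Khan~\cite{Kha17} carried out a related surgery computation for manifolds homotopy equivalent to the product of a circle and a lens space. Their groups $\Z/n\times\Z$ are not knot groups.

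\subsection*{Conventions}
We work in the topological category. A $2$-knot is an oriented locally flat $2$-sphere in the oriented $4$-sphere. Orientation preserving homeomorphisms of $S^4$ are isotopic to the identity, so ambient isotopy of knots is the same as oriented homeomorphism of pairs. We use normal bundles and transversality as in~\cite[Chapter~9]{FQ}. The groups $\pi_n$ are solvable, so surgery and the $s$-cobordism theorem are available for them~\cite[Chapters~7 and~11]{FQ}. We write $C=\langle a\rangle$ for the commutator subgroup of $\pi_n$, and $\chi_j$ for the character of $C$ with $\chi_j(a)=\zeta^j$. We abbreviate $L_i(\Z[G])$ to $L_i(G)$.

\section{Corollaries to Theorem~\ref{thm:prime}}\label{sec:corollaries}

Throughout this section $p$ is an odd prime with $h_p$ odd. We use that $\rho_j(K)$ is the Casson-Gordon signature $\sigma(V,\chi_j)$ of any closed oriented hypersurface $V\subset M(K)$ dual to the preferred generator of $H^1(M(K);\Z)$. In particular it depends only on the oriented manifold $M(K)$, this generator, and the marking.

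\begin{corollary}
The invariant $\sigma_1$ is a bijection from the isotopy classes of $2$-knots with group $\Z/3\rtimes\Z$ to the integers congruent to $\pm1$ modulo $12$. The $2$-twist spun trefoil, with its two orientations, corresponds to $\pm1$.
\end{corollary}

\begin{proof}
For $p=3$ the marking is unique. If $\sigma_1\equiv1\pmod3$ then condition~\eqref{item:mod4} reads $\sigma_1\equiv1\pmod4$, and if $\sigma_1\equiv-1\pmod 3$ it reads $\sigma_1\equiv-1\pmod 4$. The last sentence follows from Example~\ref{ex:model} and Lemma~\ref{lem:lens}.
\end{proof}

\begin{corollary}
For a $2$-knot $K$ with group $\pi_p$, the following are equivalent.
\begin{enumerate}
\item $K$ is isotopic to the $2$-twist spin of a two-bridge knot, with some orientation.
\item $K$ is fibred.
\item $K$ bounds a locally flat punctured lens space $L(p,q)$ for some $q$.
\item There is an oriented lens space $L$ and an isomorphism $\pi_1(L)\cong C$ such that $\rho_j(K)=\sigma(L,\chi_j)$ for every $j$.
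\end{enumerate}
\end{corollary}

\begin{proof}
Zeeman's theorem~\cite{Zee65} shows that (1) implies (2). The closed fibre of a fibred knot with group $\pi_p$ has fundamental group $C$, so it is a lens space by geometrisation. Thus (2) implies (3).

Given (3), cap off the hypersurface to obtain $L\subset M(K)$. A lift of $L$ generates the third homology of the infinite cyclic cover, which surjects onto $H_3(C)$ by Lemma~\ref{lem:cover}. So $\pi_1(L)\to C$ is nontrivial, hence an isomorphism, and (4) holds.

Finally assume (4). By Example~\ref{ex:model}, $L$ is the closed fibre of the $2$-twist spin of a two-bridge knot. With a suitable marking, this knot has the same signatures as $K$, and Theorem~\ref{thm:prime} gives (1).
\end{proof}

The next two statements extend properties that are known for the twist spins themselves; see~\cite{Gif66} and~\cite[Chapter~17]{Hil02}.

\begin{corollary}
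Every $2$-knot with group $\pi_p$ is isotopic to its Gluck twist, and to the knot obtained by reversing the orientation of $S^4$.
\end{corollary}

\begin{proof}
A Gluck twist changes neither $M(K)$ nor the meridian. Reversing the orientation of $S^4$, while keeping that of $K$, reverses both the orientation of $M(K)$ and the meridian. In either case the oriented hypersurface $V$ is unchanged, and hence so are the $\rho_j$.
\end{proof}

\begin{corollary}
Let $d>1$ be odd. Every $2$-knot $K$ with group $\pi_p$ is the fixed set of a semifree locally linear action of $\Z/d$ on $S^4$.
\end{corollary}

\begin{proof}
Let $\Sigma$ be the $d$-fold cyclic cover of $S^4$ branched along $K$, and let $\wt K\subset\Sigma$ be the fixed set of the covering action. Its complement has group $\langle a,t^d\rangle\cong\pi_p$, which is normally generated by the meridian $t^d$. So $\Sigma$ is simply connected with Euler characteristic $2$, and it is therefore homeomorphic to $S^4$. The manifold $M(\wt K)$ is the $d$-fold cyclic cover of $M(K)$, and a lift of $V$ is dual to the generator of its first cohomology. Hence $\rho_j(\wt K)=\rho_j(K)$ for all $j$, and $\wt K$ is equivalent to $K$.
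\end{proof}

\section{Setting up the surgery problem}\label{sec:setup}

The manifold $M(K)$ is the union of the exterior of $K$ and $S^1\times D^3$. It is oriented, it has the homology of $S^1\times S^3$, and its fundamental group is the group of $K$. We begin with some facts from~\cite[Chapters~11 and~15]{Hil02}, including a proof in order to fix our conventions. We write $\wt M$ for the universal cover and $M'$ for the infinite cyclic cover.

\begin{lemma}\label{lem:cover}
Let $M$ be a closed oriented $4$-manifold with $\chi(M)=0$ and $H_1(M)\cong\Z$, generated by $t\in\pi_1(M)$. Suppose the commutator subgroup $C$ of $\pi=\pi_1(M)$ is cyclic and nontrivial.
\begin{enumerate}
\item The group $C$ has finite odd order $n$, and $t$ acts on it by inversion.
\item The map $M\to B\pi$ is, up to homotopy, an oriented $S^3$-fibration. Its Euler class generates $H^4(\pi;\Z)\cong H^4(C;\Z)\cong\Z/n$.
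\item We have $H_3(M')\cong H_3(M)\cong\Z$. This group surjects onto $H_3(C)$, and the Hurewicz map $\pi_3(M)\to H_3(M)$ is multiplication by $\pm n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ act on $C$ as multiplication by $v$. Since $H_1(M)\cong\Z$, multiplication by $v-1$ is onto. This excludes $C\cong\Z$, so $C$ has finite order $n$. The cover of $M$ corresponding to $\langle t\rangle$ is closed and oriented with vanishing Euler characteristic. It is therefore $S^1\times S^3$ by~\cite[Theorem~10.7A]{FQ}, and so $\wt M\simeq S^3$.

Orient the fibre using $H_3(\wt M)\cong H^1_c(\wt M)\cong\Z$, where the first isomorphism is Poincar\'e duality and the second is determined by the ordering of the two ends given by $t$. The group $\pi$ preserves this orientation, so there is an Euler class $e\in H^4(\pi;\Z)$. Since $H^4(M';\Z)=0$, the Gysin sequence of $M'\to BC$ shows that $e$ restricts to a generator of $H^4(C;\Z)$. Since $H^3(C;\Z)=0$, the Wang sequence identifies $H^4(\pi;\Z)$ with the subgroup of $H^4(C;\Z)$ fixed by $t$. This proves (2). As $t$ acts on $H^4(C;\Z)$ by $v^2$, we also obtain $v^2\equiv1\pmod n$. But $v-1$ is invertible, so $v\equiv-1$ and $n$ is odd. This proves (1).

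The manifold $M'$ has two ends and $H^1(M';\Z)=0$, so $H_3(M')\cong H^1_c(M')\cong\Z$, with trivial action of $t$. Since $\pi_2(M')=0$, we have $H_2(M')=H_2(C)=0$ and an exact sequence $\pi_3(M')\to H_3(M')\to H_3(C)\to0$. The Wang sequence gives $H_3(M')\cong H_3(M)$, and (3) follows.
\end{proof}

From now on we fix an odd integer $n\geq3$ and write $\pi=\pi_n$.

\begin{definition}\label{def:k}
A \emph{marked manifold} is a closed oriented $4$-manifold $M$ with $\chi(M)=0$, together with an isomorphism $\pi_1(M)\cong\pi$ given up to conjugation. A map of marked manifolds is \emph{marked} if it induces the identity of $\pi$, up to conjugation. We define $k(M)\in(\Z/n)^\times$ by writing the Euler class of Lemma~\ref{lem:cover} as $k(M)\,c_1(\chi_1)^2\in H^4(C;\Z)$, and we put $k(K):=k(M(K))$.
\end{definition}

Since $n$ is odd, all elements of the coset $tC$ are conjugate under $C$. Also, conjugation by $t$ inverts $a$. So a marking of $K$ does make $M(K)$ into a marked manifold.

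Every marked manifold has the homology of $S^1\times S^3$, and hence has exactly two spin structures. The spin structure of $S^4$ restricts to the exterior of $K$ and then extends uniquely over $S^1\times D^3$. We always give $M(K)$ this spin structure.

\begin{proposition}\label{prop:bijection}
The assignment $K\mapsto M(K)$ is a bijection from the isotopy classes of marked $2$-knots with group $\pi$ to the marked spin manifolds, considered up to marked homeomorphisms that preserve the orientations and spin structures.
\end{proposition}

\begin{proof}
We construct the inverse. Given a marked spin manifold $M$, consider orientation preserving locally flat embeddings $S^1\times D^3\to M$ whose core represents the conjugacy class of $t$. Homotopic circles in a $4$-manifold are isotopic, and normal bundles are unique~\cite[Chapters~8 and~9]{FQ}. So, after an ambient isotopy, any two such embeddings either agree or differ by the nontrivial element of $\pi_1(SO(3))$. For exactly one of the two framings, the spin structure on the complement extends over the result $\Sigma$ of surgery. Choose this framing.

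As $t$ normally generates $\pi$, the manifold $\Sigma$ is simply connected. Also $\chi(\Sigma)=2$, so $\Sigma\cong S^4$ by Freedman's theorem~\cite[Section~10.1]{FQ}. The belt sphere of the surgery is a marked $2$-knot, oriented so that $t$ is a positive meridian. The two surgeries undo each other.
\end{proof}

We next need to transport spin structures along homotopy equivalences.

\begin{lemma}\label{lem:spin}
A degree one homotopy equivalence $f\colon M\to N$ of closed oriented manifolds induces a bijection $f^*$ from the spin structures on $N$ to those on $M$. This bijection is functorial, depends only on the homotopy class of $f$, and is the usual one if $f$ is a homeomorphism.
\end{lemma}

\begin{proof}
A spin structure is a homotopy class of null homotopies of the map to $K(\Z/2,2)$ given by $w_2$ of the stable normal bundle. This map depends only on the underlying spherical fibration. There is a stable fibre homotopy equivalence $\nu_M\to\nu_N$ covering $f$ that respects the classes of the Pontryagin-Thom collapse maps, and it is unique up to homotopy~\cite[Theorem~I.4.19]{Bro72}. Define $f^*$ by pulling back along it. The asserted properties follow from uniqueness.
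\end{proof}

\begin{example}[The model knots]\label{ex:model}
For $q\in(\Z/n)^\times$, let $\pi$ act on $S^3\times\R\subset\C^2\times\R$ by
\[
a(z,w,s)=(\zeta z,\zeta^qw,s),\qquad t(z,w,s)=(\ol z,\ol w,s+1).
\]
The quotient $M_q$ is a marked manifold, namely the mapping torus of complex conjugation on the lens space $L_q=S^3/C$. Over $BC$, the fibration of Lemma~\ref{lem:cover} is the sphere bundle of $\chi_1\oplus\chi_q$. We orient $S^3\times\R$ so that $k(M_q)=q$.

Define a homeomorphism $\phi$ of $M_q$ by $\phi(z,w,s)=(z,e^{2\pi is}w,s)$ for $0\leq s\leq1$. It is marked and orientation preserving. It fixes the circle $\{(1,0)\}\times[0,1]/{\sim}$, which represents $t$, and acts on its normal bundle by a full twist. Hence $\phi$ interchanges the two spin structures.

So $M_q$ determines a single marked knot $K_q$ under Proposition~\ref{prop:bijection}. Complex conjugation exhibits $L_q$ as the double branched cover of a two-bridge knot, and by~\cite{Zee65} $K_q$ is the $2$-twist spin of this knot, suitably oriented.
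\end{example}

\begin{proposition}\label{prop:homotopy}
Let $M$ and $N$ be marked spin manifolds. There is a marked degree one homotopy equivalence $M\to N$ if and only if $k(M)=k(N)$. In that case, exactly one homotopy class of such equivalences preserves the spin structures.
\end{proposition}

\begin{proof}
Regard $N\to B\pi$ as an $S^3$-fibration, and replace $M$ by a homotopy equivalent $4$-complex. Every marked map is homotopic to a lift of a fixed classifying map $M\to B\pi$. Such lifts exist, because the only obstruction is the image of the Euler class, which is torsion, in $H^4(M;\Z)\cong\Z$.

Let $d(f)\in\Z$ be the degree of a lift $f$ on $\pi_3$. By our choice of fibre orientation, $f$ is a degree one homotopy equivalence exactly when $d(f)=1$. Naturality of the transgression gives $k(N)=d(f)k(M)$. This proves that $k(M)=k(N)$ is necessary.

Two lifts $f$ and $f'$ have a primary difference in $H^3(M;\pi_3(S^3))\cong\Z$, and for fixed $f$ every class is realised by some $f'$. Evaluating the difference on the Hurewicz image of the generator of $\pi_3(M)$ gives $d(f')-d(f)$. Now suppose $k(M)=k(N)$, so that $d(f)\equiv1\pmod n$. By Lemma~\ref{lem:cover}(3), some lift has $d=1$, and any two such lifts have vanishing primary difference. The remaining obstruction to a homotopy lies in $H^4(M;\pi_4(S^3))\cong\Z/2$. Thus there are at least one and at most two homotopy classes of marked degree one homotopy equivalences.

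Put $q=k(M)$, and choose such equivalences $g\colon M\to M_q$ and $h\colon M_q\to N$. By Lemma~\ref{lem:spin} and Example~\ref{ex:model}, the maps $hg$ and $h\phi g$ act differently on spin structures. So there are exactly two classes, and one of them preserves the given spin structures.
\end{proof}

\begin{definition}\label{def:tau}
If $k(K)=k(K')$, we write $f_{K',K}\colon M(K')\to M(K)$ for the homotopy equivalence singled out by Proposition~\ref{prop:homotopy}. With $q=k(K)$, the \emph{torsion} of $K$ is $\tau(K):=\tau(f_{K,K_q})\in\Wh(\pi)$.
\end{definition}

Recall that the simple structure set $\mathcal S^s(M)$ consists of simple homotopy equivalences $g\colon N\to M$ from closed manifolds. Here $(N,g)$ and $(N_1,g_1)$ are identified if $g_1h\simeq g$ for some homeomorphism $h\colon N\to N_1$.

\begin{corollary}\label{cor:structure}
Fix a marked knot $K$. Then $K'\mapsto(M(K'),f_{K',K})$ is a bijection from the isotopy classes of marked knots with $k(K')=k(K)$ and $\tau(K')=\tau(K)$ to $\mathcal S^s(M(K))$.
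\end{corollary}

\begin{proof}
By uniqueness, $f_{K',K_q}\simeq f_{K,K_q}\circ f_{K',K}$. Inner automorphisms act trivially on $\Wh(\pi)$, so $\tau(f_{K',K})=\tau(K')-\tau(K)=0$. Uniqueness also shows that isotopic marked knots give the same structure.

If $f_{K'',K}\circ h\simeq f_{K',K}$ for a homeomorphism $h$, then $h$ preserves the markings, orientations, and spin structures. So $K'$ and $K''$ are isotopic by Proposition~\ref{prop:bijection}. Finally, given $(N,g)\in\mathcal S^s(M(K))$, pull back the marking, orientation, and spin structure along $g$. Then $N=M(K')$ for some $K'$ with $k(K')=k(K)$, and $g\simeq f_{K',K}$. Since $g$ is simple, $\tau(K')=\tau(K)$.
\end{proof}

\section{Casson-Gordon signatures}\label{sec:rho}

Let $Z$ be a compact oriented manifold, of dimension divisible by four, with a map to $BC$. Write $\sign_j(Z)$ for the signature of its intersection form with coefficients twisted by $\chi_j$, so that $\sign_0$ is the ordinary signature. We use the following standard properties; see~\cite[Chapter~13B]{Wall}. These signatures are additive under glueing along boundary components, vanish on boundaries, and are unchanged by taking the product with $\CP^2$. We have $\sign_{-j}=\sign_j$, and $\sign_j(Z)=\sign_0(Z)$ if $Z$ is closed.

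If $V$ is a closed oriented $3$-manifold over $BC$, then for some $r>0$ the union of $r$ copies of $V$ bounds a $4$-manifold $Z$ over $BC$. The Casson-Gordon signature~\cite{CG78} is
\[
\sigma(V,\chi_j):=\tfrac1r\big(\sign_j(Z)-\sign_0(Z)\big).
\]

Now let $P$ be a compact oriented manifold with a map to $B\pi$. A \emph{cross-section} of $P$ is the transverse preimage of a point under a map $P\to S^1$ that corresponds to the homomorphism $\pi\to\Z$ with $t\mapsto1$. A cross-section is oriented. It lifts to the induced infinite cyclic cover $P'$, and so it maps to $BC$. Changing the lift at most replaces $\chi_j$ by $\chi_{-j}$, which does not affect any signature. Any two cross-sections have disjoint lifts, with a compact region of $P'$ between them.

\begin{definition}\label{def:rho}
For a marked manifold $M$ with cross-section $V$, let $\rho_j(M):=\sigma(V,\chi_j)$. We put $\rho_j(K):=\rho_j(M(K))$.
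\end{definition}

\begin{lemma}\label{lem:independent}
\leavevmode
\begin{enumerate}
\item The number $\rho_j(M)$ is independent of the cross-section.
\item Let $W$ be a cobordism over $B\pi$ between marked manifolds. Then all cross-sections of $W\times\CP^2$ have the same value of $\sign_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $j$, including $j=0$, the twisted homology $H_2(M';\C_{\chi_j})$ is a summand of $H_2(\wt M;\C)=0$. So the twisted intersection forms vanish on every compact region of $M'$. Applying this to the region between lifts of two cross-sections proves (1).

Similarly $H_4(M'\times\CP^2;\C_{\chi_j})$ vanishes for $j\neq0$. For $j=0$ it is spanned by $\{\mathrm{pt}\}\times\CP^2$, which has self-intersection zero. So the twisted intersection forms also vanish on compact regions of $M'\times\CP^2$. Let $Y$ be the region between disjoint lifts of two cross-sections $Z$ and $Z_1$ of $W\times\CP^2$. Then $\partial Y$ is the union of $Z$, $-Z_1$, and two regions of the kind just considered. Hence $0=\sign_j(\partial Y)=\sign_j(Z)-\sign_j(Z_1)$.
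\end{proof}

\section{The surgery obstruction}\label{sec:obstruction}

\subsection{Forms over the commutator subgroup}

Let $R=\Z[C]$, and let $c$ be the automorphism of $R$ induced by inversion in $C$. Note that $c$ coincides with the involution of $R$. As $n$ is odd, the units of $R$ are $\pm C\times U_n$, with $U_n$ free abelian of finite rank, and the determinant identifies $\Wh(C)$ with $U_n$~\cite{Oli88}. Thus $c$ and the involution both act trivially on $\Wh(C)$.

Let $\psi\in L_4^h(C)$ be represented by an even hermitian matrix $B$ over $R$. Write $\alpha_j(\psi)$ for the signature of $B(\zeta^j)$, so that $\alpha_{-j}=\alpha_j$. The augmentation of $B$ is even and unimodular, so $B$ has even size $2r$ and $\alpha_0\in8\Z$. The unit $(-1)^r\det B$ is fixed by the involution, and its value at $\zeta^j$ has sign $(-1)^{\alpha_j/2}$. In particular it lies in $U_n$. Its class is the \emph{discriminant} $\disc(\psi)\in U_n/U_n^2$.

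The following computation is due to Wall and Bak. See also~\cite[Section~10]{HT00}, and~\cite[Section~5]{FMNOPR} for the formulation in these coordinates.

\begin{theorem}[{\cite[Chapter~13A]{Wall}, \cite{Bak75,Bak78}}]\label{thm:wallbak}
We have $L_3^s(C)=L_3^h(C)=L_5^s(C)=0$, and
\[
(\alpha_0,\alpha_1,\dots,\alpha_m)\colon L_4^s(C)\to8\Z\oplus(4\Z)^m
\]
is an isomorphism.
\end{theorem}

\begin{lemma}\label{lem:An}
The map $\psi\mapsto(\alpha_1-\alpha_0,\dots,\alpha_m-\alpha_0,\disc(\psi))$ induces an isomorphism $L_4^h(C)/L_4(1)\to A_n$.
\end{lemma}

\begin{proof}
The map is a homomorphism, and it lands in $A_n$ by the computation of signs above. The generator $E_8$ of $L_4(1)$ has trivial discriminant and $\alpha_j=8$ for all $j$, so it is sent to zero. The Rothenberg sequence~\cite[Proposition~4.1]{Sha69} reads
\[
L_4^s(C)\to L_4^h(C)\xrightarrow{\disc}U_n/U_n^2\to L_3^s(C)=0.
\]
So every discriminant occurs. The elements of $A_n$ with $u=1$ form $(4\Z)^m$, and they are all realised by $L_4^s(C)$. This proves surjectivity. An element of the kernel comes from $L_4^s(C)$ and has all $\alpha_j$ equal, so it is a multiple of $E_8$ by Theorem~\ref{thm:wallbak}.
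\end{proof}

\subsection{Forms over the knot group}

We use the twisted version of Shaneson's splitting theorem.

\begin{theorem}[{\cite{FH73}, \cite[Chapter~12B]{Wall}, \cite{Ran73}}]\label{thm:wang}
Let $c$ be an automorphism of a finitely presented group $G$ that acts trivially on $\Wh(G)$. There is an exact sequence
\[
\cdots\to L_i^h(G)\xrightarrow{\beta}L_i^s(G)\to L_i^s(G\rtimes_c\Z)\xrightarrow{\partial}L_{i-1}^h(G)\xrightarrow{\beta}L_{i-1}^s(G)\to\cdots,
\]
in which $\beta$, followed by the forgetful map to $L_i^h(G)$, is $1-c_*$.
\end{theorem}

We will need the geometric meaning of $\partial$. Let $P$ be a closed manifold of dimension at least six with fundamental group $G\rtimes_c\Z$. There is a connected hypersurface $Q\subset P$, dual to the map to $\Z$, such that $Q$ and $P\smallsetminus Q$ both have fundamental group $G$~\cite{BL66}. Let $F\colon W\to P\times I$ be a normal cobordism from the identity to a simple homotopy equivalence. By the splitting theorem of~\cite{FH73}, after a homotopy $F$ restricts to a normal map $F^{-1}(Q\times I)\to Q\times I$ that is a homotopy equivalence on the boundary. Then $\partial$ sends the surgery obstruction of $F$ to that of this restriction.

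\begin{proposition}\label{prop:L}
The group $L_4^s(\pi)$ is torsion-free, and $\partial\colon L_5^s(\pi)\to L_4^h(C)$ is an isomorphism.
\end{proposition}

\begin{proof}
For $\psi\in L_4^h(C)$ we have $\alpha_j(c_*\psi)=\alpha_{-j}(\psi)=\alpha_j(\psi)$. So all the signatures of $\beta(\psi)$ vanish, and $\beta(\psi)=0$ by Theorem~\ref{thm:wallbak}. Since $L_5^s(C)=0$ and $L_3^h(C)=0$, Theorem~\ref{thm:wang} gives $L_5^s(\pi)\cong L_4^h(C)$ and $L_4^s(\pi)\cong L_4^s(C)$.
\end{proof}

\subsection{The obstruction and the Casson-Gordon signatures}

We orient the cross-sections of a cobordism so that their boundary is the cross-section of the outgoing end minus that of the incoming end. This fixes the sign of $\partial$.

\begin{proposition}\label{prop:change}
Let $M$ be a marked manifold, and let $F\colon W\to M\times I$ be a normal cobordism from the identity to a simple homotopy equivalence $N\to M$, with surgery obstruction $\theta\in L_5^s(\pi)$. Give $N$ the induced marking. Then
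\[
\rho_j(N)-\rho_j(M)=\alpha_j(\partial\theta)-\alpha_0(\partial\theta).
\]
\end{proposition}

\begin{proof}
Let $Z$ be a cross-section of $W$. It is a cobordism between cross-sections of $M$ and $N$, so
\[
\rho_j(N)-\rho_j(M)=\sign_j(Z)-\sign_0(Z).
\]
It therefore suffices to show that $\sign_j(Z)=\alpha_j(\partial\theta)$ for every $j$.

By periodicity~\cite[Theorem~9.9]{Wall}, the map $F\times\Id_{\CP^2}$ also has surgery obstruction $\theta$. Apply the description of $\partial$ with $P=M\times\CP^2$. This gives a cross-section $Z_1$ of $W\times\CP^2$ and a normal map $Z_1\to Q\times I$ with obstruction $\partial\theta$. The signatures of a surgery obstruction are the differences between the twisted signatures of the source and of the target, and those of $Q\times I$ vanish. Using Lemma~\ref{lem:independent}(2), we conclude that
\[
\alpha_j(\partial\theta)=\sign_j(Z_1)=\sign_j(Z\times\CP^2)=\sign_j(Z).\qedhere
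\]
\end{proof}

\section{The Whitehead torsion}\label{sec:torsion}

\begin{proposition}\label{prop:realise}
For each $q\in(\Z/n)^\times$, the torsions of the marked knots with $k(K)=q$ are exactly the elements of $\Wh^-(\pi)$.
\end{proposition}

\begin{proof}
Closed manifolds are simple Poincar\'e complexes~\cite[Essay~III]{KS77}. If $g\colon X\to Y$ is a homotopy equivalence of finite oriented $4$-dimensional Poincar\'e complexes, then the torsions of their duality maps differ, up to sign, by $\tau(g)+\ol{\tau(g)}$; see~\cite[Chapter~2]{Wall}. Hence $\tau(K)\in\Wh^-(\pi)$.

Conversely, let $x\in\Wh^-(\pi)$. Choose a finite complex $Y$ and a homotopy equivalence $g\colon M_q\to Y$ with torsion $-x$. By the same formula, $Y$ is a simple Poincar\'e complex. View $g$ as a degree one normal map. Its obstruction in $L_4^s(\pi)$ becomes trivial in $L_4^h(\pi)$, so it has order at most two by the Rothenberg sequence. By Proposition~\ref{prop:L} it vanishes. Surgery~\cite[Theorem~11.3A]{FQ} now provides a closed $4$-manifold $N$ and a simple homotopy equivalence $N\to Y$.

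Composing with a homotopy inverse of $g$, we obtain a homotopy equivalence $f\colon N\to M_q$ with torsion $x$. Pull back the marking, orientation, and spin structure along $f$. The marked knot $K$ corresponding to $N$ has $k(K)=q$ and $f_{K,K_q}\simeq f$, so $\tau(K)=x$.
\end{proof}

To describe $\Wh^-(\pi)$ we use the formula of Farrell and Hsiang~\cite{FH70} for the twisted Laurent ring $\Z[\pi]=R_c[t,t^{-1}]$. Let $N_+$ and $N_-$ be the kernels of the maps to $K_1(R)$ from $K_1(R_c[t])$ and $K_1(R_c[t^{-1}])$ respectively. Then $N_+\oplus N_-$ injects into $\Wh(\pi)$. Since $c$ acts trivially on $\Wh(C)$, the quotient $X$ fits into an exact sequence
\begin{equation}\label{eq:FH}
0\to\Wh(C)\to X\to\wt K_0(R)^c\to0.
\end{equation}
The last map has the following property. If $P$ is a finitely generated projective $R$-module and $\varphi\colon P\to P$ is a $c$-semilinear bijection, then the automorphism
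\begin{equation}\label{eq:Phi}
\Phi\colon\Z[\pi]\otimes_RP\to\Z[\pi]\otimes_RP,\qquad\lambda\otimes y\mapsto\lambda t\otimes\varphi(y),
\end{equation}
is sent to $[P]$.

\begin{proposition}\label{prop:wh}
There is an exact sequence
\[
0\to N_+\to\Wh^-(\pi)\to\{y\in\wt K_0(R)^c\mid 2y=0\}.
\]
If $n=p$ is prime then $N_+=0$. If in addition $h_p$ is odd, then $\Wh^-(\pi)=0$.
\end{proposition}

\begin{proof}
The involution interchanges $N_+$ and $N_-$. So it descends to $X$, and the kernel of $\Wh^-(\pi)\to X$ is $\{y-\ol y\mid y\in N_+\}\cong N_+$.

We claim that the involution on $X$ is trivial. The ring $R$ is commutative and noetherian of dimension one, with connected spectrum, so $\wt K_0(R)$ is its Picard group. This group is finite. A class fixed by $c$ is represented by a rank one module $P$ with $c(P)\cong P$, and hence it is the image of an automorphism $\Phi$ as in~\eqref{eq:Phi}.

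The dual of $\Phi$ is an automorphism of $\Z[\pi]\otimes_RP^*$ of the same form, but with $t^{-1}$ in place of $t$. It is therefore sent to $-[P^*]$. Here $P^*$ is $\Hom_R(P,R)$ with the module structure twisted by the involution of $R$, which equals $c$. Thus $-[P^*]=[c(P)]=[P]$.

So the involution is trivial on both outer terms of~\eqref{eq:FH}. The map $y\mapsto\ol y-y$ then factors through a homomorphism from the finite group $\wt K_0(R)^c$ to the torsion-free group $\Wh(C)$. This homomorphism is zero, which proves the claim.

It follows that the image of $\Wh^-(\pi)$ in $X$ is annihilated by $2$. So it meets $\Wh(C)$ trivially and injects into $\wt K_0(R)^c$. This gives the exact sequence.

Now let $n=p$ be prime. Then $R$ is the fibre product of $\Z$ and $\Z[\zeta]$ over $\F_p$. Likewise $R_c[t]$ is the fibre product of $\Z[t]$ and $\Z[\zeta]_c[t]$ over $\F_p[t]$, with all maps surjective. By~\cite[Section~6]{Mil71} there is an exact sequence
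\[
0=K_2(\F_p[t])\to K_1(R_c[t])\to K_1(\Z[t])\oplus K_1(\Z[\zeta]_c[t]).
\]
The rings $\Z$ and $\Z[\zeta]$ are regular, so their twisted Nil groups vanish~\cite{FH70}. Hence $N_+=0$. Finally, $\wt K_0(R)$ is the class group of $\Z[\zeta]$ by Rim's theorem~\cite[Section~3]{Mil71}, and so it has no $2$-torsion if $h_p$ is odd.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proposition}\label{prop:action}
Let $M$ be a marked manifold. Then $L_5^s(\pi)$ acts transitively on $\mathcal S^s(M)$, and the stabiliser of the identity is $\partial^{-1}(L_4(1))$.
\end{proposition}

\begin{proof}
We use the surgery exact sequence~\cite[Section~11.3]{FQ}
\[
\mathcal N(M\times I,\partial)\to L_5^s(\pi)\to\mathcal S^s(M)\to\mathcal N(M).
\]
We have $\mathcal N(M)\cong H^2(M;\Z/2)\oplus H^4(M;\Z)$. The first summand is zero, and the second is detected by the difference between the signatures of the source and the target. So every homotopy equivalence has trivial normal invariant, and the action is transitive.

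The stabiliser is the image of $\mathcal N(M\times I,\partial)\cong H_5(M;\LL)$, where $\LL$ is the $1$-connective quadratic $L$-spectrum of $\Z$. The surgery obstruction map is the assembly map, and it factors through $H_5(B\pi;\LL)$~\cite[Chapter~18]{Ran92}. In the Atiyah-Hirzebruch spectral sequence, the only terms contributing to this group are $H_1(\pi;\Z)\cong\Z$ and $H_3(\pi;\Z/2)$. The latter vanishes because $n$ is odd.

So, for a circle $S^1\to M$ representing $t$, the composite
\[
H_5(S^1;\LL)\to H_5(M;\LL)\to H_5(B\pi;\LL)
\]
is onto. The stabiliser is therefore generated by the product of this circle with the generator $E_8$ of $L_4(1)$. The isomorphism $\partial$ takes this element to $\pm E_8$.
\end{proof}

\begin{definition}\label{def:delta}
Suppose that $k(K)=k(K')$ and $\tau(K)=\tau(K')$. Let $\theta\in L_5^s(\pi)$ be the surgery obstruction of a normal cobordism from the identity of $M(K)$ to $f_{K',K}$. We define $\delta(K,K'):=\disc(\partial\theta)$.
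\end{definition}

By Proposition~\ref{prop:action} such a cobordism exists, and $\partial\theta$ is well defined modulo $L_4(1)$. So $\delta(K,K')$ is well defined.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:bijection} and~\ref{prop:homotopy}, and the topological invariance of Whitehead torsion, $k$ and $\tau$ are invariants of marked knots. They take all the stated values by Proposition~\ref{prop:realise}.

Now fix $K$. Corollary~\ref{cor:structure} identifies the isotopy classes of marked knots $K'$ satisfying \eqref{item:k} and \eqref{item:tau} with $\mathcal S^s(M(K))$. Propositions~\ref{prop:action} and~\ref{prop:L}, together with Lemma~\ref{lem:An}, give bijections
\[
\mathcal S^s(M(K))\cong L_5^s(\pi)/\partial^{-1}(L_4(1))\cong L_4^h(C)/L_4(1)\cong A_n.
\]
By Proposition~\ref{prop:change} and Definition~\ref{def:delta}, the composite is the assignment in the statement of the theorem. It takes $K$ to the neutral element. Hence $K'$ is isotopic to $K$ exactly when \eqref{item:rho} and \eqref{item:delta} also hold.
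\end{proof}

\section{Proof of Theorem~\ref{thm:prime}}\label{sec:prime}

In this section $n=p=2m+1$ is prime. Let
\[
\Lambda:=\{\alpha\in(2\Z)^m\mid\alpha_1+\dots+\alpha_m\equiv0\pmod4\}.
\]

\begin{lemma}\label{lem:units}
If $h_p$ is odd, then forgetting the discriminant is an isomorphism $A_p\to\Lambda$.
\end{lemma}

\begin{proof}
We must show that taking the signs of $u(\zeta),\dots,u(\zeta^m)$ maps $U_p/U_p^2$ isomorphically onto the subgroup of $\{\pm1\}^m$ consisting of the vectors with product $1$.

Let $E$ be the unit group of the real field $F=\Q(\zeta+\zeta^{-1})$. Since $R$ is the fibre product of $\Z$ and $\Z[\zeta]$ over $\F_p$, evaluation at $\zeta$ identifies $U_p$ with the group of $e\in E$ such that $e\equiv1\pmod{1-\zeta}$. This group is free abelian of rank $m-1$. The norm from $F$ to $\Q$ of such a unit is $\pm1$ and is congruent to $1$ modulo $p$, so it equals $1$. Hence the signs have product $1$. Both groups have order $2^{m-1}$, so it remains to prove injectivity.

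The narrow class number of $F$ is odd. Otherwise $F$ would have a quadratic extension $F_1$ that is unramified at all finite primes. Since $\Q(\zeta)/F$ is ramified at $p$, the field $F_1(\zeta)$ would be an unramified quadratic extension of $\Q(\zeta)$, contradicting the assumption on $h_p$.

The index of $E^2$ in the group of totally positive units divides the narrow class number and is a power of two, so it is $1$. Thus a totally positive $u\in U_p$ equals $e^2$ for some $e\in E$. Then $e\equiv\pm1\pmod{1-\zeta}$, so one of $\pm e$ lies in $U_p$, and $u\in U_p^2$.
\end{proof}

Next we compute the signatures of the model knots. Given $q\in(\Z/p)^\times$, let $r_x\in\{1,\dots,p-1\}$ be the residue of $q^{-1}x$, for $1\leq x\leq m$. Put
\[
T_j(q):=(2r_j-p)+2\sum_{x=1}^{j-1}(2r_x-p),\qquad T(q):=(T_1(q),\dots,T_m(q)).
\]
Observe that $T(-q)=-T(q)$.

\begin{lemma}\label{lem:lens}
There is a sign $\varepsilon$, independent of $q$ and $j$, such that $\sigma_j(K_q)=T_j(\varepsilon q)$. Each $T_j(q)$ is odd, and
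\[
T_j(q)\equiv2q^{-1}j^2\pmod p,\qquad\sum_{j=1}^mT_j(q)\equiv pm+1-\Big(\frac qp\Big)\pmod4.
\]
\end{lemma}

\begin{proof}
The lens space $L_q$ is a cross-section of $M_q$. By~\cite[Theorem~2.4 and Proposition~2.12]{APS75}, up to a sign that depends only on orientation conventions, $p\,\sigma(L_q,\chi_j)$ equals
\[
\sum_{l=1}^{p-1}(\zeta^{jl}-1)\cot\frac{\pi l}{p}\cot\frac{\pi lq}{p}.
\]
Since $\cot(\pi l/p)=i(\zeta^l+1)/(\zeta^l-1)$, we have
\[
(\zeta^{jl}-1)\cot\frac{\pi l}p=i\Big(1+\zeta^{jl}+2\sum_{x=1}^{j-1}\zeta^{xl}\Big).
\]
By the finite Fourier expansion of the sawtooth function, $i\sum_{l=1}^{p-1}\zeta^{xl}\cot(\pi lq/p)$ equals $2r_x-p$ for $1\leq x\leq m$, and it vanishes for $x=0$. So the sum equals $T_j(q)$, which proves the first claim.

It is clear from the definition that $T_j(q)$ is odd. Modulo $p$ it is $2q^{-1}(j+j(j-1))=2q^{-1}j^2$.

For the last congruence, first note that $T_j(1)=p-2j(p-j)\equiv p\pmod4$. Choose an odd positive integer $b$ with $bq\equiv1\pmod p$. Then $r_j=bj-p\lfloor bj/p\rfloor$, and so
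\[
T_j(q)-T_j(1)\equiv2(r_j-j)\equiv2\lfloor bj/p\rfloor\pmod4.
\]
By Eisenstein's lemma, $\sum_{j=1}^m\lfloor bj/p\rfloor$ is even exactly when $b$, or equivalently $q$, is a square modulo $p$. Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
By Proposition~\ref{prop:wh}, every marked knot with group $\pi_p$ has $\tau=0$. Apply Theorem~\ref{thm:main} with $K=K_q$. By Lemmas~\ref{lem:units} and~\ref{lem:lens}, the tuple $(\sigma_1,\dots,\sigma_m)$ maps the isotopy classes of marked knots with $k$-invariant $q$ bijectively onto the coset $T(\varepsilon q)+p\Lambda$. For distinct $q$ these cosets are disjoint, because their first coordinates differ modulo $p$.

It remains to identify the union of the cosets $T(q)+p\Lambda$. By Lemma~\ref{lem:lens}, a tuple in this coset has odd entries and satisfies~\eqref{item:modp}. Since $\big(\frac{2\sigma_1}p\big)=\big(\frac{4q^{-1}}p\big)=\big(\frac qp\big)$, it also satisfies~\eqref{item:mod4}.

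Conversely, let $\sigma$ be a tuple of odd integers satisfying \eqref{item:modp} and \eqref{item:mod4}, and define $q$ by $\sigma_1\equiv2q^{-1}\pmod p$. Then every entry of $\sigma-T(q)$ is divisible by $2p$, and the sum of the entries is divisible by $4$. Hence $\sigma\in T(q)+p\Lambda$.
\end{proof}

\begin{thebibliography}{FMN{\etalchar{+}}21}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[APS75]{APS75}
M.~F. Atiyah, V.~K. Patodi, and I.~M. Singer, \emph{Spectral asymmetry and Riemannian geometry. II}, Math. Proc. Cambridge Philos. Soc. \textbf{78} (1975).

\bibitem[Bak75]{Bak75}
A.~Bak, \emph{Odd dimension surgery groups of odd torsion groups vanish}, Topology \textbf{14} (1975).

\bibitem[Bak78]{Bak78}
A.~Bak, \emph{The computation of even dimension surgery groups of odd torsion groups}, Comm. Algebra \textbf{6} (1978).

\bibitem[Bro72]{Bro72}
W.~Browder, \emph{Surgery on simply-connected manifolds}, Springer, 1972.

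\bibitem[BL66]{BL66}
W.~Browder and J.~Levine, \emph{Fibering manifolds over a circle}, Comment. Math. Helv. \textbf{40} (1966).

\bibitem[CG78]{CG78}
A.~J. Casson and C.~McA. Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. \textbf{32}, Part 2, Amer. Math. Soc., 1978.

\bibitem[FH70]{FH70}
F.~T. Farrell and W.-C. Hsiang, \emph{A formula for $K_1R_\alpha[T]$}, Proc. Sympos. Pure Math. \textbf{17}, Amer. Math. Soc., 1970.

\bibitem[FH73]{FH73}
F.~T. Farrell and W.-C. Hsiang, \emph{Manifolds with $\pi_1=G\times_\alpha T$}, Amer. J. Math. \textbf{95} (1973).

\bibitem[FMN+21]{FMNOPR}
P.~Feller, A.~N. Miller, M.~Nagel, P.~Orson, M.~Powell, and A.~Ray, \emph{Embedding spheres in knot traces}, Compos. Math. \textbf{157} (2021).

\bibitem[Fox62]{Fox62}
R.~H. Fox, \emph{A quick trip through knot theory}, Topology of 3-manifolds and related topics, Prentice-Hall, 1962.

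\bibitem[FQ90]{FQ}
M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[Gif66]{Gif66}
C.~H. Giffen, \emph{The generalized Smith conjecture}, Amer. J. Math. \textbf{88} (1966).

\bibitem[HT00]{HT00}
I.~Hambleton and L.~R. Taylor, \emph{A guide to the calculation of the surgery obstruction groups for finite groups}, Surveys on surgery theory, Vol.~1, Princeton University Press, 2000.

\bibitem[Hil02]{Hil02}
J.~A. Hillman, \emph{Four-manifolds, geometries and knots}, Geom. Topol. Monogr. \textbf{5}, 2002.

\bibitem[Hil09]{Hil09}
J.~A. Hillman, \emph{Strongly minimal $PD_4$-complexes}, Topology Appl. \textbf{156} (2009).

\bibitem[Hil11]{Hil11}
J.~A. Hillman, \emph{2-knots with solvable groups}, J. Knot Theory Ramifications \textbf{20} (2011).

\bibitem[HH13]{HH13}
J.~A. Hillman and J.~Howie, \emph{Seifert fibered knot manifolds}, J. Knot Theory Ramifications \textbf{22} (2013).

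\bibitem[Kha17]{Kha17}
Q.~Khan, \emph{Free transformations of $S^1\times S^n$ of square-free odd period}, Indiana Univ. Math. J. \textbf{66} (2017).

\bibitem[KS77]{KS77}
R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton University Press, 1977.

\bibitem[Mil71]{Mil71}
J.~Milnor, \emph{Introduction to algebraic $K$-theory}, Princeton University Press, 1971.

\bibitem[Oli88]{Oli88}
R.~Oliver, \emph{Whitehead groups of finite groups}, Cambridge University Press, 1988.

\bibitem[Ran73]{Ran73}
A.~A. Ranicki, \emph{Algebraic $L$-theory III. Twisted Laurent extensions}, Lecture Notes in Math. \textbf{343}, Springer, 1973.

\bibitem[Ran92]{Ran92}
A.~A. Ranicki, \emph{Algebraic $L$-theory and topological manifolds}, Cambridge University Press, 1992.

\bibitem[Rub83]{Rub83}
D.~Ruberman, \emph{Doubly slice knots and the Casson-Gordon invariants}, Trans. Amer. Math. Soc. \textbf{279} (1983).

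\bibitem[Sha69]{Sha69}
J.~L. Shaneson, \emph{Wall's surgery obstruction groups for $G\times\Z$}, Ann. of Math. \textbf{90} (1969).

\bibitem[Wal99]{Wall}
C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

\bibitem[Was97]{Was97}
L.~C. Washington, \emph{Introduction to cyclotomic fields}, second edition, Springer, 1997.

\bibitem[Zee65]{Zee65}
E.~C. Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. \textbf{115} (1965).

\end{thebibliography}

\end{document}
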